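\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\HH{{\mathbb H}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\vx{{\boldsymbol x}}
\def\vy{{\boldsymbol y}}
\def\vc{{\boldsymbol c}}
\def\vn{{\boldsymbol n}}
\def\ve{{\boldsymbol e}}
\def\vxi{{\boldsymbol \xi}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\SL{\operatorname{SL}}
\def\tr{\operatorname{tr}}
\newcommand{\smatr}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Eisenstein series and the Ramanujan--Petersson bound]{The Ramanujan--Petersson bound in a half-plane for Eisenstein series of non-congruence and non-arithmetic lattices}
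\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite index subgroup of the modular group, we prove the conjectured bound $O(|m|^{\Re(s)-1/2+\epsilon})$ for the Fourier coefficients of Eisenstein series when $\Re(s)>79/80$. Given $\sigma_0>79/80$, we prove the same bound for $\Re(s)\geq\sigma_0$ for infinitely many commensurability classes of non-arithmetic lattices. The main step is a power saving for generalized Kloosterman sums, on average over the modulus, which does not deteriorate as the frequency grows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\Gamma$ be a non-cocompact lattice in $G=\SL(2,\RR)$ containing $-I$, and let $\HH$ be the upper half-plane. Fix representatives $\eta_1,\ldots,\eta_\kappa$ of the cusps, and elements $h_j\in G$ with $h_j\eta_j=\infty$ and $h_j\Gamma_{\eta_j}h_j^{-1}=\pm N_\ZZ$, where $N_\ZZ=\smatr1\ZZ01$. The Eisenstein series
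\[
E_j(z,s)=\sum_{\gamma\in\Gamma_{\eta_j}\backslash\Gamma}\Im(h_j\gamma z)^s
\]
converges absolutely for $\Re(s)>1$ and continues meromorphically in $s$. With $z=x+iy$ and $e(x)=e^{2\pi ix}$, its expansion at $\eta_l$ is
\begin{equation}\label{Fourier}
E_j(h_l^{-1}z,s)=\delta_{j,l}y^s+\varphi_{j,l}(s)y^{1-s}+\sum_{m\neq0}\psi^{(j)}_{m,l}(s)\sqrt y\,K_{s-\frac12}(2\pi|m|y)e(mx).
\end{equation}
For congruence groups the coefficients are essentially divisor sums, and so satisfy the \emph{Ramanujan--Petersson bound}
\begin{equation}\label{RP}
\psi^{(j)}_{m,l}(s)\ll_{\Gamma,s,\epsilon}|m|^{\Re(s)-\frac12+\epsilon}
\end{equation}
for $\Re(s)\geq\frac12$. (Poles of $E_j$ are excluded throughout.) Edwards \cite[Remark 5]{Ed} suggested that \eqref{RP} might hold in this range for non-arithmetic lattices too. It is trivial for $\Re(s)>1$. We prove it in a half-plane reaching into the critical strip, for a class of lattices with rational entries.

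For $\Gamma<\SL(2,\QQ)$, let $D_\Gamma(R)$ be the least common denominator of the entries of all $\gamma\in\Gamma$ of operator norm $\|\gamma\|\leq R$, and put
\[
\lambda(\Gamma):=\limsup_{R\to\infty}\frac{\log D_\Gamma(R)}{\log R},\qquad \sigma_\Gamma:=\frac{79+51\lambda(\Gamma)}{80}.
\]
Thus $\sigma_\Gamma<1$ precisely when $\lambda(\Gamma)<\frac1{51}$. In the next statement, $S_{l,j}(m,0;c)$ is the generalized Ramanujan sum \eqref{Kldef}, with trivial multiplier.

\begin{thm}\label{thm1}
Let $\Gamma<\SL(2,\QQ)$ satisfy $\lambda(\Gamma)<\frac1{51}$, and let $\sigma=\Re(s)\in(\sigma_\Gamma,1]$. For $m\neq0$, $1\leq Q\leq|m|^{1/4}$ and $\epsilon>0$,
\[
\psi^{(j)}_{m,l}(s)=\frac{2\pi^s|m|^{s-\frac12}}{\Gamma(s)}\bigg(\sum_{0<c\leq Q}\frac{S_{l,j}(m,0;c)}{c^{2s}}+O_{\Gamma,s,\epsilon}\big(Q^{2(\sigma_\Gamma-\sigma)}|m|^\epsilon\big)\bigg).
\]
In particular, \eqref{RP} holds whenever $\Re(s)>\sigma_\Gamma$.
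\end{thm}

Subgroups of $\SL(2,\ZZ)$ have $\lambda=0$. In Appendix \ref{AppA} we construct explicit non-arithmetic lattices with $\lambda$ arbitrarily small. Hence:

\begin{cor}\label{cor1}
The bound \eqref{RP} holds for $\Re(s)>\frac{79}{80}$ for every finite index subgroup of the modular group. For each $\sigma_0>\frac{79}{80}$, it holds for $\Re(s)\geq\sigma_0$ for infinitely many pairwise incommensurable non-arithmetic lattices.
\end{cor}

The proof allows any real weight, and also gives the following.

\begin{thm}\label{thmhol}
Let $\Gamma$ be as in Theorem \ref{thm1}. Let $f$ be a modular form for $\Gamma$ of real weight $w>2\sigma_\Gamma$ with a unitary multiplier system, holomorphic on $\HH$ and at the cusps. Its Fourier coefficients at any cusp satisfy $a(m)\ll_{f,\epsilon}m^{w-1+\epsilon}$ for $m\geq1$.
\end{thm}

For example, the $m$th coefficient of $\big(\sum_{n\in\ZZ}e(n^2z)\big)^r$ is $O(m^{r/2-1+\epsilon})$ for every real $r>\frac{79}{20}$.

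\begin{remark}
The exponent in Theorem \ref{thm1} is optimal. Let $e(-ma_0/c_0)$ be a term of one of the Ramanujan sums. Multiply the expression in parentheses by $e(ma_0/c_0)$, take $Q=M^{1/8}$, and average over $M<m\leq2M$. The fractions $a/c$ that occur are $Q^{-2}$-separated modulo $1$, so the average tends to $c_0^{-2s}\neq0$.
\end{remark}

\begin{remark}
For cusp forms, normalized so that the conjectured exponent is $0$, the Rankin--Selberg method gives the exponent $\frac3{10}$ on non-congruence subgroups \cite{Sel}. On general lattices the exponent $\frac13$ is due to Good \cite{Good} for holomorphic forms and, after Sarnak \cite{Sar}, to Bernstein and Reznikov \cite{BR} for Maass forms. Edwards \cite{Ed} obtained $\frac37$ for Eisenstein series on the critical line. Interpolating any such bound with the trivial one for $\Re(s)>1$ misses the exponent in \eqref{RP} by a positive multiple of $1-\Re(s)$. We know of no earlier proof of \eqref{RP} in a half-plane $\Re(s)>\sigma_0$, $\sigma_0<1$, for a non-arithmetic lattice or for general non-congruence subgroups. Similarly, in Theorem \ref{thmhol} the exponent $w-1$ is classical for $w\geq2$, whereas the classical exponent for $w<2$ is $\frac w2$; see \cite{Pet,Leh}.
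\end{remark}

\begin{remark}
We do not prove the whole conjecture. Our results say nothing new on the critical line or about cusp forms, and they do not cover generic lattices or the non-arithmetic Hecke triangle groups. The constant $\frac{79}{80}$ has not been optimized.
\end{remark}

\begin{remark}
Theorems \ref{thm1} and \ref{thmhol} follow from Theorem \ref{thm2}, an estimate for sums of about $C^2$ terms $e(ma/c)$ with $c\leq C$. To lose only $|m|^\epsilon$, one must save a \emph{fixed} power of $C$ even when $m$ is an arbitrarily large power of $C$. The methods of Weyl and Vinogradov do not give this.

We factor the elements of $\Gamma$ into a long and a short part, apply Cauchy--Schwarz, and let the long variable run over all integer vectors. This step follows the treatment of thin orbits by Bourgain and Kontorovich \cite{BK}; see \cite{BD} for a related use of factorization to prove Fourier decay. It leads to sums $\sum_k f_k(c,c')e(km/cc')$ in which $f_k$ has period $k$. The components of the $f_k$ with large period are nearly independent, and we control them by a fourth moment that does not involve $m$. The other components are controlled by the divisor bound, through a count of points near a hyperbola of the kind familiar from the divisor problem (cf.\ \cite{IM}). The divisor bound is the only place where a large $m$ costs anything.
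\end{remark}

\section{Kloosterman sums and Fourier coefficients}

\subsection{Preliminaries}\label{prelims}
We write $\tau(n)$ and $\sigma_1(n)$ for the number and the sum of the divisors of $n$. The value of $\epsilon$ may change from line to line.

Fix $w\in\RR$. For $g=\smatr abcd\in G$ put $J(g,z)=e^{iw\arg(cz+d)}$, with $\arg\in(-\pi,\pi]$, and $(F|g)(z)=J(g,z)^{-1}F(gz)$. Then $F|AB=\varpi(A,B)(F|A)|B$, where
\[
\varpi(A,B)=J(A,Bz)J(B,z)J(AB,z)^{-1}
\]
is independent of $z$. The three arguments involved combine to a multiple of $2\pi$. Inspecting their ranges shows that if $AB$ has positive lower left entry, then
\begin{equation}\label{signs}
\varpi(A,B)=\begin{cases}e(-w)&\text{if $A$ and $B$ both have negative lower left entry,}\\1&\text{otherwise.}\end{cases}
\end{equation}

Let $\nu$ be a unitary multiplier system of weight $w$ for $\Gamma$ (see \cite[Chapter 2]{Iw}), and call $F$ \emph{automorphic} if $F|\gamma=\nu(\gamma)F$ for all $\gamma\in\Gamma$. Set $h_0=I$ and $F_j=F|h_j^{-1}$ for $0\leq j\leq\kappa$. For $M\in h_l\Gamma h_j^{-1}$ we have $F_l|M=\nu_{l,j}(M)F_j$, where $\nu_{l,j}(M)$ has modulus one and does not depend on $F$. Moreover
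\begin{equation}\label{numult}
\nu_{l,j}(AB)=\varpi(A,B)\nu_{l,0}(A)\nu_{0,j}(B)\qquad(A\in h_l\Gamma,\ B\in\Gamma h_j^{-1}).
\end{equation}
From now on $1\leq j,l\leq\kappa$. There are $\alpha_j\in[0,1)$, depending only on $\nu$, such that $F_j(z+1)=e(\alpha_j)F_j(z)$.

By Shimizu's lemma, the lower left entry $c$ of an element of $h_l\Gamma h_j^{-1}$ satisfies $|c|\geq1$, unless $j=l$ and the element lies in $\pm N_\ZZ$. Let $V_j$ be the set of first columns of the matrices in $\Gamma h_j^{-1}$, and $V_l'$ the set of bottom rows of the matrices in $h_l\Gamma$. It follows that
\begin{equation}\label{sep}
|\det(\vx,\vx')|\geq1\qquad(\vx,\vx'\in V_j,\ \vx'\neq\pm\vx),
\end{equation}
and likewise for $V_l'$.

\subsection{Kloosterman sums}
For $m\in\alpha_l+\ZZ$, $n\in\alpha_j+\ZZ$ and real $c>0$, define
\begin{equation}\label{Kldef}
S_{l,j}(m,n;c):=\sum_{M=\smatr a*cd\in N_\ZZ\backslash h_l\Gamma h_j^{-1}/N_\ZZ}\nu_{l,j}(M)\,e\Big(-\frac{ma+nd}c\Big).
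\end{equation}
By \eqref{sep}, the fractions $a/c$ belonging to distinct double cosets with $0<c\leq C$ are $C^{-2}$-separated modulo $1$. This gives the trivial bound
\begin{equation}\label{trivial}
\sum_{0<c\leq C}|S_{l,j}(m,n;c)|\leq C^2.
\end{equation}
Our main estimate improves on it.

\begin{thm}\label{thm2}
Let $\Gamma<\SL(2,\QQ)$ satisfy $\lambda(\Gamma)<\frac1{51}$, and fix $B_0\geq1$. For $|m|\geq1$ and $1\leq C\leq B_0|m|^{1/2}$,
\[
\sum_{0<c\leq C}|S_{l,j}(m,n;c)|\ll_{\Gamma,B_0,\epsilon}(1+|n|)\,C^{2\sigma_\Gamma}|m|^\epsilon.
\]
\end{thm}

\subsection{Proof of Theorems \ref{thm1} and \ref{thmhol} assuming Theorem \ref{thm2}}
Only the growth of the form in the cusps is needed for the upper bounds.

\begin{prop}\label{general}
Let $\Gamma$ be as in Theorem \ref{thm2}, $\sigma>\sigma_\Gamma$ and $y_0>0$. Let $F$ be smooth and automorphic, with $\partial_x^pF_j(x+iy)\ll y^\sigma$ for $y\geq1$, $0\leq p\leq3$ and all $j$. For $m\in\alpha_l+\ZZ$ with $|m|\geq1$, and $y=y_0/|m|$,
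\[
\int_0^1F_l(x+iy)e(-mx)\,dx\ll_{F,\sigma,y_0,\epsilon}|m|^{\sigma-1+\epsilon}.
\]
\end{prop}

\begin{proof}
Choose $0<t_0<\frac12$ so that every $z\in\HH$ has $\Im(h_j\gamma z)\geq2t_0$ for some $j$ and $\gamma$. Let $\chi\geq0$ be smooth, zero on $(0,t_0]$ and one on $[2t_0,\infty)$. The locally finite sum
\[
\Theta(z)=\sum_j\sum_{\gamma\in\Gamma_{\eta_j}\backslash\Gamma}\chi(\Im(h_j\gamma z))
\]
is smooth, $\Gamma$-invariant and at least $1$, and $\Theta(h_j^{-1}z)=1$ when $\Im(z)>1/t_0$. Put
\[
\Phi_j(x+it)=\frac{\chi(t)F_j(x+it)}{\Theta(h_j^{-1}(x+it))}=\sum_{n\in\alpha_j+\ZZ}\Phi_{j,n}(t)e(nx).
\]
Then $\Phi_{j,n}(t)$ vanishes for $t\leq t_0$, and is $O((1+|n|)^{-3}t^\sigma)$ by partial integration. Multiplying $F$ by $\Theta/\Theta$ gives
\[
F_l(z)=\sum_j\sum_{M\in h_l\Gamma h_j^{-1}/\pm N_\ZZ}\nu_{l,j}(M)J(M,M^{-1}z)\Phi_j(M^{-1}z).
\]
We may assume $y<t_0$, so that only $M=\smatr abcd$ with $c>0$ contribute. For $z=\frac ac+\zeta$ we have $M^{-1}z=-\frac dc-\frac1{c^2\zeta}$. Unfolding, we get
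\begin{equation}\label{unfold}
\int_0^1F_l(x+iy)e(-mx)\,dx=\sum_j\sum_n\sum_{c>0}S_{l,j}(m,n;c)I_{j,n}(c),
\end{equation}
where, with $\zeta=x+iy$,
\[
I_{j,n}(c)=\int_\RR\Phi_{j,n}\Big(\frac y{c^2|\zeta|^2}\Big)e\Big(-\frac{nx}{c^2|\zeta|^2}-mx\Big)e^{iw\arg(-1/\zeta)}\,dx.
\]
This integral vanishes for $c^2\geq|m|/(t_0y_0)$. Since $\sigma>\frac12$, it is always $O((1+|n|)^{-3}y^{1-\sigma}c^{-2\sigma})$. By Theorem \ref{thm2} and dyadic summation, for any $Q\geq1$ the terms of \eqref{unfold} with $c>Q$ contribute
\begin{equation}\label{tail}
\ll Q^{2(\sigma_\Gamma-\sigma)}|m|^{\sigma-1+\epsilon}.
\end{equation}
Take $Q=1$, and use \eqref{trivial} for $c\leq1$.
\end{proof}

Theorem \ref{thmhol} is the case $F=y^{w/2}f$, $\sigma=\frac w2$, $y_0=1$, where the integral equals $e^{-2\pi}m^{-w/2}a(m)$.

For Theorem \ref{thm1}, take $w=0$, $\nu=1$ and $F=E_{j_0}(\cdot,s)$, and choose $y_0$ with $K_{s-1/2}(2\pi y_0)\neq0$. We may assume that $|m|$ is large. The left-hand side of \eqref{unfold} is $\psi^{(j_0)}_{m,l}(s)\sqrt yK_{s-1/2}(2\pi y_0)$. The non-constant part of \eqref{Fourier} decays rapidly together with its derivatives, so
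\[
\Phi_{j,n}(t)=\delta_{j,j_0}\delta_{n,0}t^s+O\big((1+|n|)^{-3}\min\{t^\sigma,t^{1-\sigma}\}\big)\qquad(t>0).
\]
The minimum is non-decreasing in $t$, and in $I_{j,n}(c)$ we have $t\leq y/(cx)^2$. The usual integral formula for the $K$-Bessel function therefore gives
\[
I_{j,n}(c)=\delta_{j,j_0}\delta_{n,0}\frac{2\pi^s|m|^{s-\frac12}}{\Gamma(s)c^{2s}}\sqrt y\,K_{s-\frac12}(2\pi y_0)+O\Big(\frac{\sqrt y}{c(1+|n|)^{3}}\Big).
\]
We use this for $c\leq Q$, and \eqref{tail} for $c>Q$. By \eqref{trivial}, the errors from $c\leq Q$ total $O(Q|m|^{-1/2})$, which is dominated by \eqref{tail} since $Q\leq|m|^{1/4}$. Dividing by $\sqrt yK_{s-1/2}(2\pi y_0)$ proves the formula, and $Q=1$ gives \eqref{RP}. \qed

\section{Sums of periodic functions}
Call $f:\ZZ^2\to\mathbb C$ \emph{homogeneous of period $k$} if $f(\vn)$ depends only on $\vn$ modulo $k$, and $f(t\vn)=f(\vn)$ for all integers $t$ coprime to $k$. This section proves the following estimate.

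\begin{prop}\label{periodic}
Let $1\leq K\leq N^{4/9}$ and $\mu\in\RR\setminus\{0\}$. For $1\leq k\leq K$, let $f_k$ be homogeneous of period $k$ with $|f_k|\leq1$. Then
\[
\sum_{N\leq n,n'\leq2N}\bigg|\sum_{k\leq K}f_k(n,n')e\Big(\frac{k\mu}{nn'}\Big)\bigg|^2\ll_\epsilon\Big(1+\frac{N^2}{|\mu|}\Big)N^2K^{7/4}(N+|\mu|)^\epsilon.
\]
\end{prop}

\subsection{Three lemmas}

\begin{lem}\label{divisor}
Let $N\geq1$, $L\in\RR\setminus\{0\}$ and $\theta\in\RR$. Let $d\geq1$ be an integer and $0<\Delta\leq1/d$. The number of $n\in[N,2N]$ in a given class modulo $d$ for which $L/n-\theta$ is within $\Delta$ of an integer is
\[
\ll_\epsilon\Big(1+\frac N{|L|}\Big)\Big(1+N\sqrt{\Delta/d}\Big)\Big(\frac{|L|+N}\Delta\Big)^\epsilon.
\]
\end{lem}

\begin{proof}
Put $\delta=\sqrt{d\Delta}\leq1$. If $|L|\leq4N\delta$, the trivial bound $1+N/d$ suffices, so assume $|L|>4N\delta$. By Dirichlet's theorem there are integers $p$ and $1\leq q\leq1/\delta$ with $|qd\theta-p|\leq\delta$. Suppose $n\equiv n_0\pmod d$ and $|L/n-\theta-a|\leq\Delta$ with $a\in\ZZ$. Put $b=p+qda$. Then $|qdL/n-b|\leq2\delta$, so
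\[
|bn-qdL|\leq4N\delta,\qquad bn\equiv pn_0\pmod d.
\]
Thus $bn$ takes at most $1+8N\delta/d$ values. Each is a non-zero integer of size at most $|L|/\Delta+4N$, and $n$ is one of its divisors.
\end{proof}

\begin{lem}\label{poisson}
Fix $W\in C_c^\infty(\RR^2)$. If $f$ is homogeneous of period $q$, with $|f|\leq1$ and mean value $\langle f\rangle$, then
\[
\sum_{\vn\in\ZZ^2}W(\vn/N)f(\vn)=N^2\widehat W(0)\langle f\rangle+O_{W,\epsilon}(q^{1+\epsilon}).
\]
\end{lem}

\begin{proof}
Put $\widehat f(\vxi)=q^{-2}\sum_{\vn\bmod q}f(\vn)e(-\vxi\cdot\vn/q)$. Replace $\vn$ by $t\vn$ and average over the units $t$. The resulting Ramanujan sum has modulus at most $\gcd(q,\vxi\cdot\vn)$. For $r\mid q$, the proportion of $\vn$ with $r\mid\vxi\cdot\vn$ is $\gcd(r,\vxi)/r$. Hence
\[
|\widehat f(\vxi)|\leq\tau(q)\gcd(q,\vxi)/\varphi(q),
\]
where $\varphi$ is Euler's function. We have $\sum_{\vxi\neq0}|\widehat W(t\vxi)|\ll t^{-2}$ for all $t>0$. By Poisson summation, the error in the lemma is therefore
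\[
\ll N^2q^{-1+\epsilon}\sum_{r\mid q}r\Big(\frac q{Nr}\Big)^2\ll q^{1+2\epsilon}.\qedhere
\]
\end{proof}

Call a quadruple of positive integers $k_1,\ldots,k_4\leq K$ \emph{linked} if $k_1+k_2=k_3+k_4$ and there are divisors $d_i\mid k_i$ with $d_i>K^{1/4}$, each dividing the least common multiple of the other three.

\begin{lem}\label{linked}
There are $O_\epsilon(K^{5/2+\epsilon})$ linked quadruples.
\end{lem}

\begin{proof}
Those with $\gcd(k_i,k_j)\geq K^{1/2}$ for some $i\neq j$ number
\[
\ll K\sum_{r\geq K^{1/2}}(K/r)^2\ll K^{5/2}.
\]
For any other, put $r=\gcd(k_1,\ldots,k_4)$, $k_i=rk_i'$ and $r_{ij}=\gcd(k_i',k_j')$. By the linear equation no prime divides three of the $k_i'$, so the six numbers $r_{ij}$ are pairwise coprime. Also $d_i\mid r\prod_{j\neq i}r_{ij}$. Multiplying over $i$ gives $r^2\prod_{i<j}r_{ij}>K^{1/2}$.

Choose a minimal, possibly empty, set of pairs for which the product $P$ of the corresponding $r_{ij}$ satisfies $r^2P>K^{1/2}$. Since $r_{ij}<K^{1/2}$, minimality gives $rP\leq K$. Given $P$, there are $O(K^\epsilon)$ choices of these pairs and their $r_{ij}$.

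For the chosen pairs, the conditions $r_{ij}\mid k_i'$, $r_{ij}\mid k_j'$ are congruences modulo $P$. They define a subgroup of index $P^2$ in the rank three lattice $k_1'+k_2'=k_3'+k_4'$. As $P\leq K/r$, this subgroup has $O((K/r)^3P^{-2})$ points in our range. The total is
\[
\ll K^{3+\epsilon}\sum_{r\leq K}r^{-3}\sum_{P>K^{1/2}/r^2}P^{-2}\ll K^{5/2+2\epsilon}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{periodic}}
Expand $f_k$ in the additive characters of $(\ZZ/k\ZZ)^2$. For $d\mid k$, let $f_{k,d}$ be the part formed by the characters of order exactly $d$. It has period $d$, and is homogeneous of period $k$. The part formed by the characters of order dividing $d$ is an average of translates of $f_k$, so M\"obius inversion gives $|f_{k,d}|\leq\tau(d)$. Write $\mathcal E=(1+N^2/|\mu|)(N+|\mu|)^\epsilon$.

\emph{Small periods.} For $d\leq K^{1/4}$, put
\[
Z_d(n,n')=\sum_{h\leq K/d}f_{dh,d}(n,n')\,e\Big(h\frac{d\mu}{nn'}\Big).
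\]
Fix $n$ and the class of $n'$ modulo $d$, so that the coefficients are constant. Apply Lemma \ref{divisor} to $n'$, with $L=d\mu/n$ and $\Delta=d/K$. It shows that every arc of length $\Delta$ in $\RR/\ZZ$ contains $O(\mathcal ENK^{-1/2})$ of the points $d\mu/nn'$, counted with multiplicity. These points can thus be split into $O(\mathcal ENK^{-1/2})$ sets, each $\Delta/2$-separated. By the large sieve inequality \cite[Theorem 7.7]{IK}, the sum of $|Z_d|^2$ over one such set is $O(\tau(d)^2(K/d)^2)$. Summing over the sets, the classes and $n$ gives
\[
\sum_{n,n'}|Z_d(n,n')|^2\ll\mathcal EN^2K^{3/2}d^{-1}.
\]
By Minkowski's inequality, $\sum_{n,n'}|\sum_{d\leq K^{1/4}}Z_d|^2\ll\mathcal EN^2K^{7/4}$.

\emph{Large periods.} Put $f_k^*=\sum_{d\mid k,\,d>K^{1/4}}f_{k,d}\ll k^\epsilon$ and $Z(\vn,\theta)=\sum_{k\leq K}f_k^*(\vn)e(k\theta)$. The trigonometric polynomial $Z^2$ has at most $2K$ terms, so
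\[
\sup_\theta|Z(\vn,\theta)|^4\leq2K\int_0^1|Z(\vn,\theta)|^4\,d\theta=2K\sum_{k_1+k_2=k_3+k_4}\big(f^*_{k_1}f^*_{k_2}\overline{f^*_{k_3}f^*_{k_4}}\big)(\vn).
\]
Each product on the right is homogeneous of period $k_1k_2k_3k_4\leq K^4$. If four characters have trivial product, the order of each divides the least common multiple of the other orders. So the product has mean zero unless the quadruple is linked. Take $W\geq0$ with $W\geq1$ on $[1,2]^2$. Lemmas \ref{poisson} and \ref{linked} give
\[
\sum_{\vn\in[N,2N]^2}\sup_\theta|Z(\vn,\theta)|^4\ll K^{1+\epsilon}\big(N^2K^{5/2}+K^3\cdot K^4\big)\ll N^2K^{7/2+\epsilon},
\]
because $K^{9/2}\leq N^2$. By Cauchy--Schwarz, $\sum_\vn\sup_\theta|Z|^2\ll N^2K^{7/4+\epsilon}$. Adding the two parts completes the proof. \qed

\section{Bilinear forms}

\subsection{Integer vectors}
In this section $\vx$ denotes a column vector and $\vy$ a row vector. For $\vy\neq0$, choose $A_\vy\in G$ with bottom row $\vy$. If $A_\vy\vx=(a,c)^{\mathsf T}$ with $c=\vy\vx\neq0$, put $\xi(\vy,\vx)=a/c$. Another choice of $A_\vy$ changes $\xi$ by a quantity independent of $\vx$. Since $\det A_\vy=1$,
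\begin{equation}\label{diff}
\xi(\vy,\vx)-\xi(\vy,\vx')=\frac{\det(\vx,\vx')}{(\vy\vx)(\vy\vx')}.
\end{equation}
We use the regions
\begin{align*}
\Omega&=\{(x_1,x_2)^{\mathsf T}:1\leq x_1\leq2,\ |x_2|\leq\tfrac14\},\\
\Omega'&=\{(y_1,y_2):\tfrac12\leq y_1\leq2,\ |y_2|\leq y_1\}.
\end{align*}
Let $g\in G$ and $X,Y\geq1$. A subset of $Xg\Omega$ whose pairwise determinants have modulus at least $1$ has $O(X^2)$ elements, since the slopes $x_2/x_1$ are $\gg X^{-2}$ apart. Similarly, such a subset of $Y\Omega'g^{-1}$ has $O(Y^2)$ elements.

\begin{prop}\label{bilinear}
Let $g\in G$, $X\geq1$, $Y\geq X^4$, $C=XY$ and $\mu\in\RR\setminus\{0\}$. Let $\cX\subset\ZZ^2\cap Xg\Omega$ consist of pairwise non-parallel vectors. Let $\beta$ and $b$ be functions bounded by $1$, with $b$ supported in $[C,2C]$. Then
\begin{multline*}
\sum_{\vy\in\ZZ^2\cap Y\Omega'g^{-1}}\bigg|\sum_{\vx\in\cX}\beta(\vx)b(\vy\vx)e\big(\mu\xi(\vy,\vx)\big)\bigg|^2\\
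\ll_\epsilon\|g\|^2\Big(1+\frac{C^2}{|\mu|}\Big)^{1/2}Y^2X^{15/4}(C+|\mu|)^\epsilon.
\end{multline*}
\end{prop}

\begin{proof}
Fix $\omega\in C_c^\infty((-2,2))$ with $0\leq\omega\leq1$ and $\omega=1$ on $[-1,1]$. Give a real row $\vy$ with $\vy g=y_1(1,p)$ the weight $\omega(p)$, and give it weight zero if the first coordinate of $\vy g$ vanishes. By positivity we may sum over all $\vy\in\ZZ^2$ with this weight. For $\vx=Xg(x_1,x_2)^{\mathsf T}\in\cX$ and $|p|\leq2$ we have
\begin{equation}\label{range}
\vy\vx=Xy_1(x_1+px_2),\qquad\tfrac12\leq x_1+px_2\leq\tfrac52.
\end{equation}
So only $\vy$ with $|\vy|\ll\|g\|Y$ contribute. On expanding the square, the terms $\vx=\vx'$ give $O(\|g\|^2Y^2X^2)$.

\emph{Rewriting the off-diagonal terms.} For $\vx\neq\vx'$, let $M$ be the matrix with columns $\vx,\vx'$, and let $k=\det M$. Then $0<|k|\leq K:=X^2$, and by symmetry we may take $k>0$. The vector $\vc=(c,c')=\vy M$ runs over the lattice $\ZZ^2M$, which has index $k$ in $\ZZ^2$.

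The weight of $\vy$ is $\omega_M(u)$, where $u=c'/c\in[\frac12,2]$ and $\omega_M(u)$ is the weight of $(1,u)M^{-1}$. We have
\[
u=\frac{x_1'+px_2'}{x_1+px_2},\qquad\frac{du}{dp}=\frac k{K(x_1+px_2)^2},
\]
so $\omega_M$ is smooth and $\omega_M'\ll K/k$. By \eqref{diff}, the off-diagonal terms contribute at most $2T$, where
\begin{gather*}
T=\sum_{C\leq c,c'\leq2C}\bigg|\sum_{k\leq K}f_k(\vc,c'/c)\,e\Big(\frac{k\mu}{cc'}\Big)\bigg|,\\
f_k(\vc,u)=\sum_{\substack{M:\ \det M=k\\ \vc\in\ZZ^2M}}\beta(\vx)\overline{\beta(\vx')}\omega_M(u).
\end{gather*}
For each $u$, both $f_k$ and $\partial_uf_k$ are homogeneous of period $k$ in $\vc$. We claim that
\begin{equation}\label{fkbound}
|f_k(\vc,u)|+\frac kK|\partial_uf_k(\vc,u)|\ll\|g\|^2\sigma_1(\gcd(c,c',k)).
\end{equation}

The lattices of index $k$ have bases $(a,0)$, $(a',k/a)$ with $a\mid k$ and $0\leq a'<a$. Moving $\vc$ to the first axis by $\SL(2,\ZZ)$, we see that exactly $\sigma_1(\gcd(c,c',k))$ of them contain $\vc$. It thus suffices to show that each lattice arises from $O(\|g\|^2)$ matrices $M$ with $u\in\operatorname{supp}\omega_M$. For such $M$, a calculation gives
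\[
g^{-1}M\begin{pmatrix}1/X&-uX/k\\0&X/k\end{pmatrix}=\begin{pmatrix}x_1&-p/(x_1+px_2)\\x_2&1/(x_1+px_2)\end{pmatrix},
\]
which lies in a fixed compact subset of $G$ by \eqref{range}. Two such matrices $M$ with the same lattice therefore differ on the left by some $\gamma\in\SL(2,\ZZ)$ with $g^{-1}\gamma g$ bounded. That is, $\gamma$ moves the point $gi$ a bounded distance. If $z$ is the translate of $gi$ in the standard fundamental domain of $\SL(2,\ZZ)$, there are $O(\Im(z))$ such $\gamma$, and $\Im(z)\leq\|g\|^2$. This proves \eqref{fkbound}.

\emph{Estimating $T$.} We split the sum according to $r=\gcd(c,c')$. Since $\sum_{k\leq K}\sigma_1(\gcd(r,k))\leq K\tau(r)$, the terms with $r>K^{1/4}$ contribute
\[
\ll\|g\|^2\sum_{r>K^{1/4}}(C/r)^2K\tau(r)\ll\|g\|^2C^{2+\epsilon}K^{3/4}.
\]
Now fix $r\leq K^{1/4}$, and put $N=C/r\geq X^{9/2}=K^{9/4}$. For a power of two $1\leq R\leq K$ and $\vn=(n,n')\in[N,2N]^2$, let
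\[
\phi_\vn(u)=\sum_{\substack{K/2R<k\leq K/R\\\gcd(n,n',k)=1}}f_k(r\vn,u)\,e\Big(\frac{k\mu r^{-2}}{nn'}\Big).
\]
The coprimality condition is automatic for the primitive $\vn$ that occur in $T$. For general $\vn$ it preserves homogeneity, and by \eqref{fkbound} it makes the coefficients of $\phi_\vn$ and $R^{-1}\phi_\vn'$ of size $O(\|g\|^2\sigma_1(r))$. As in Gallagher's proof of the large sieve \cite{Ga}, we use
\[
\sup_{u\in[1/2,2]}|\phi_\vn(u)|^2\ll R\int_{1/2}^2\big(|\phi_\vn(u)|^2+|R^{-1}\phi_\vn'(u)|^2\big)\,du.
\]
Applying Proposition \ref{periodic} for each $u$ gives
\[
\sum_\vn\sup_u|\phi_\vn(u)|^2\ll\|g\|^4\sigma_1(r)^2\Big(1+\frac{C^2}{|\mu|}\Big)N^2R\,(K/R)^{7/4}(C+|\mu|)^\epsilon.
\]
Apply Cauchy--Schwarz in $\vn$, then sum over $R$ and $r$, using $\sum_{r\leq K}\sigma_1(r)r^{-2}\ll K^\epsilon$. We obtain
\[
T\ll\|g\|^2(1+C^2/|\mu|)^{1/2}C^2K^{7/8}(C+|\mu|)^\epsilon,
\]
and $C^2K^{7/8}=Y^2X^{15/4}$.
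\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
It suffices to bound
\[
\mathcal S=\sum_{C<c\leq2C}|S_{l,j}(m,n;c)|.
\]
Put $X=C^{1/5}$ and $Y=C^{4/5}$, and fix $\lambda$ with $\lambda(\Gamma)<\lambda<\frac1{51}$.

\emph{Factorization.} For $\vy\in V_l'$ choose $A_\vy\in h_l\Gamma$ with bottom row $\vy$. For $\vx\in V_j$ choose $B_\vx\in\Gamma h_j^{-1}$ with first column $\vx$. Let $G$ act on pairs by $g(\vy,\vx)=(\vy g^{-1},g\vx)$. The map $(\vy,\vx)\mapsto A_\vy B_\vx=\smatr a*cd$ identifies $\Gamma\backslash(V_l'\times V_j)$ with $N_\ZZ\backslash h_l\Gamma h_j^{-1}/N_\ZZ$, and $c=\vy\vx$.

The action of $G$ on the real pairs with a given product $c>0$ is simply transitive. Hence the Haar measure of
\[
\{g\in G:\ \vx\in Xg\Omega,\ \vy\in Y\Omega'g^{-1}\}
\]
depends only on $t=c/C$. It equals the measure $v(t)$ of the compact set of $g$ with $g^{-1}\ve_1\in\Omega$ and $t\ve_1^{\mathsf T}g\in\Omega'$, where $\ve_1=(1,0)^{\mathsf T}$. For $1\leq t\leq2$ this set contains a fixed neighbourhood of $\smatr{2/3}00{3/2}$, so $v(t)\gg1$.

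Choose $b(c)\ll1$, supported in $(C,2C]$, so that $b(c)v(c/C)S_{l,j}(m,n;c)=|S_{l,j}(m,n;c)|$ there. Put $\cX_g=V_j\cap Xg\Omega$ and $\cY_g=V_l'\cap Y\Omega'g^{-1}$. For any fundamental domain $\mathcal F$ of $\Gamma\backslash G$, unfolding gives
\[
\mathcal S=\int_{\mathcal F}\mathcal S_g\,dg,\qquad\mathcal S_g=\sum_{\vy\in\cY_g}\sum_{\vx\in\cX_g}b(\vy\vx)\nu_{l,j}(A_\vy B_\vx)\,e\Big(-\frac{ma+nd}c\Big).
\]
By \eqref{sep}, the elements of $\cX_g$ are pairwise non-parallel, $\#\cX_g\ll X^2$ and $\#\cY_g\ll Y^2$.

\emph{Separation of variables.} We have $a/c=\xi(\vy,\vx)$. Write
\[
g^{-1}B_\vx=\begin{pmatrix}Xx_1&0\\Xx_2&1/(Xx_1)\end{pmatrix}\begin{pmatrix}1&\theta_\vx\\0&1\end{pmatrix}.
\]
Multiplying on the left by $\vy g$ shows that $d/c=\theta_\vx+O(X^{-2})$ when $c\geq C$. So replacing $d/c$ by $\theta_\vx$ changes $\mathcal S_g$ by $O(|n|Y^2)$.

Split $\cY_g$ into two parts according to whether the first coordinate of $\vy$ is negative. By \eqref{signs} and \eqref{numult}, on each part the multiplier is a function of $\vy$ times a function of $\vx$. Cauchy--Schwarz now gives
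\begin{equation}\label{Sg}
\mathcal S_g\ll|n|Y^2+Y\sup_{|\beta|\leq1}\bigg(\sum_{\vy\in\cY_g}\Big|\sum_{\vx\in\cX_g}\beta(\vx)b(\vy\vx)e\big(-m\xi(\vy,\vx)\big)\Big|^2\bigg)^{1/2}.
\end{equation}

\emph{Clearing denominators.} The cusps of $\Gamma$ are rational, so $h_j^{-1}\ve_1$ is a real multiple of an integer vector. By \eqref{sep} we have $|\vx|\gg1$ on $V_j$. Reducing the second column of $B_\vx$ modulo the first, we see that $\vx=\gamma h_j^{-1}\ve_1$ for some $\gamma\in\Gamma$ with $\|\gamma\|\ll|\vx|$. Since $|\vx|\ll\|g\|X$ on $\cX_g$, the definition of $\lambda(\Gamma)$ provides a real number $D_1$ with
\[
D_1\cX_g\subset\ZZ^2,\qquad1\leq D_1\ll(\|g\|X)^\lambda.
\]
The same argument applies to rows. After passing to a suitable integer multiple, it provides $D_2$ with
\[
D_2\cY_g\subset\ZZ^2,\qquad D_1^4\leq D_2\ll(\|g\|X)^{4\lambda}.
\]
Taking $A_{D_2\vy}=\smatr{1/D_2}00{D_2}A_\vy$, we have $\xi(D_2\vy,D_1\vx)=D_2^{-2}\xi(\vy,\vx)$. We can therefore apply Proposition \ref{bilinear} with $D_1X$, $D_2Y$ and $-D_2^2m$ in place of $X$, $Y$ and $\mu$. The quantity $C^2/|\mu|$ becomes $D_1^2C^2/|m|\ll D_1^2$. Thus \eqref{Sg} yields
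\begin{align*}
\mathcal S_g&\ll|n|Y^2+\|g\|\,D_2D_1^{19/8}\,Y^2X^{15/8}(\|g\||m|)^\epsilon\\
&\ll|n|C^{8/5}+\|g\|^{9/8+\epsilon}C^{(79+51\lambda)/40}|m|^\epsilon.
\end{align*}

Choose $\mathcal F$ inside a finite union of Siegel sets. At height $y$ in a cusp we have $\|g\|\asymp\sqrt y$, and the measure is $y^{-2}\,dy$. So $\|g\|^{9/8+\epsilon}$ is integrable over $\mathcal F$. Finally, take $\lambda$ close enough to $\lambda(\Gamma)$ that the difference is absorbed by $|m|^\epsilon$, which is possible since $C\ll|m|^{1/2}$. \qed

\appendix
\section{Non-arithmetic lattices with small denominators}\label{AppA}
Many non-arithmetic lattices with rational entries are known; see for example \cite{LR,No}. To make $\lambda$ small, we twist a congruence surface along a closed geodesic with a wide collar.

\begin{prop}
For every prime $q\geq11$ there is a non-cocompact, non-arithmetic lattice $\Gamma_q<\SL(2,\ZZ[\frac17])$ containing $-I$, with $\lambda(\Gamma_q)\leq2\log7/\log q$. These lattices lie in infinitely many commensurability classes.
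\end{prop}

\begin{proof}
Let $P=\smatr0210$, and let $\ell$ be the geodesic joining its fixed points $\pm\sqrt2$. The matrix $t=\frac17\smatr9849=\frac17(9I+4P)\in G$ translates along $\ell$. Put
\[
\Delta_q=\{\gamma\in\SL(2,\ZZ):\gamma P\equiv P\gamma\bmod q\}.
\]
This is a congruence group containing $-I$ and the translation $3I+2P$ along $\ell$.

\emph{The translates of $\ell$.} For $\gamma\in\Delta_q$ write $P'=\gamma P\gamma^{-1}=\smatr abc{-a}$. Then $a^2+bc=2$ and $P'\equiv P\bmod q$, and $\gamma\ell$ has endpoints $(a\pm\sqrt2)/c$. The integer $\tr(PP')-4=\det(P'-P)$ is divisible by $q^2$.

If it vanishes, then $\ell$ and $\gamma\ell$ share an endpoint, and by Galois conjugation they share both. Hence $P'=\pm P$, and the congruence forces $P'=P$. Otherwise
\[
\cosh\operatorname{dist}(\ell,\gamma\ell)=\tfrac14|\tr(PP')|\geq\tfrac14q^2-1.
\]
So distinct translates are at least $\log q$ apart, and no element of $\Delta_q$ reverses $\ell$. Thus $\ell$ projects to a simple closed geodesic that avoids the cone points.

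All the translates avoid the horoball $\Im(z)>\sqrt2$ and its images under $\SL(2,\ZZ)$. A translate meets the imaginary axis only if $bc>0$. Together with $a^2+bc=2$ and the congruence, this forces $P'=P$. Consequently, the horoballs at $\infty$ and $0$ lie in the two components $\Pi_0$ and $\Pi_1$ of $\HH\setminus\Delta_q\ell$ adjacent to $\ell$.

\emph{The twist.} Cut $\Delta_q\backslash\HH$ along this geodesic and reglue it with the twist $t$. We use the standard description of this Fenchel--Nielsen deformation (cf.\ \cite{Ke}). Suppose a component $\Pi$ is separated from $\Pi_0$ by $\gamma_1\ell,\ldots,\gamma_n\ell$, in that order. Put $T_\Pi=t_1\cdots t_n$, where $t_i=\gamma_it^{\pm1}\gamma_i^{-1}$ translates to the left as seen from $\Pi_0$. The sets $T_\Pi\overline\Pi$ tile $\HH$, with the same adjacencies as the sets $\overline\Pi$. The new surface is $\Gamma_q\backslash\HH$, where $\Gamma_q=\rho(\Delta_q)$ and
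\[
\rho(\gamma)=T_{\gamma\Pi}\,\gamma\,T_\Pi^{-1}\qquad\text{for every component }\Pi.
\]

If $n$ translates of $\ell$ separate $\Pi_0$ from $\gamma\Pi_0$, then $7^n\rho(\gamma)$ is integral. Fix $z_0\in\Pi_0$. A path from $z_0$ to $\rho(\gamma)z_0$ must cross $n-1$ tiles from one side to another, so
\[
(n-1)\log q\leq\operatorname{dist}(z_0,\rho(\gamma)z_0)\leq2\log\|\rho(\gamma)\|+O(1).
\]
This gives the bound on $\lambda(\Gamma_q)$.

\emph{Non-arithmeticity.} The matrices $u=\smatr1q01$ and $u^{\mathsf T}$ lie in $\Delta_q$, and preserve $\Pi_0$ and $\Pi_1$ respectively. Therefore
\[
\tr\rho(uu^{\mathsf T})=\tr\big(u\,t^{\pm1}u^{\mathsf T}t^{\mp1}\big)=2+\tfrac{81}{49}q^2.
\]
Traces in an arithmetic lattice are algebraic integers \cite{Ta}, so $\Gamma_q$ is not arithmetic.

Finally, for hyperbolic $\gamma\in\Gamma_q$, divide the logarithm of the denominator of $\tr\gamma$ by the logarithm of the spectral radius of $\gamma$. This ratio is unchanged by conjugation and by taking powers, so its supremum is a commensurability invariant. Taking high powers shows that the supremum is at most $\lambda(\Gamma_q)$, and the trace above shows that it is positive. Since $\lambda(\Gamma_q)\to0$, it takes infinitely many values.
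\end{proof}

\begin{thebibliography}{99}
\bibitem{BR} J. Bernstein and A. Reznikov, \emph{Analytic continuation of representations and estimates of automorphic forms}, Ann. of Math. 150 (1999).
\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017).
\bibitem{BK} J. Bourgain and A. Kontorovich, \emph{On Zaremba's conjecture}, Ann. of Math. 180 (2014).
\bibitem{Ed} S. C. Edwards, \emph{Renormalization of integrals of products of Eisenstein series and analytic continuation of representations}, arXiv:1809.07605.
\bibitem{Ga} P. X. Gallagher, \emph{The large sieve}, Mathematika 14 (1967).
\bibitem{Good} A. Good, \emph{Cusp forms and eigenfunctions of the Laplacian}, Math. Ann. 255 (1981).
\bibitem{Iw} H. Iwaniec, \emph{Topics in classical automorphic forms}, Amer. Math. Soc., 1997.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
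\bibitem{IM} H. Iwaniec and C. J. Mozzochi, \emph{On the divisor and circle problems}, J. Number Theory 29 (1988).
\bibitem{Ke} S. P. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. 117 (1983).
\bibitem{Leh} J. Lehner, \emph{On automorphic forms of negative dimension}, Illinois J. Math. 8 (1964).
\bibitem{LR} D. D. Long and A. W. Reid, \emph{Pseudomodular surfaces}, J. Reine Angew. Math. 552 (2002).
\bibitem{No} M. Norfleet, \emph{Many examples of non-cocompact Fuchsian groups sitting in $\mathrm{PSL}_2(\QQ)$}, arXiv:1209.6616.
\bibitem{Pet} H. Petersson, \emph{\"Uber Betragmittelwerte und die Fourier-Koeffizienten der ganzen automorphen Formen}, Arch. Math. 9 (1958).
\bibitem{Sar} P. Sarnak, \emph{Integrals of products of eigenfunctions}, Internat. Math. Res. Notices (1994).
\bibitem{Sel} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8, Amer. Math. Soc., 1965.
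\bibitem{Ta} K. Takeuchi, \emph{A characterization of arithmetic Fuchsian groups}, J. Math. Soc. Japan 27 (1975).
\end{thebibliography}
\end{document}
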